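# Bott vanishing and Hochschild cohomology of flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Buch, Thomsen, Lauritzen and Mehta that a flag variety G/P satisfies Bott vanishing only if it is a product of projective spaces. We also settle the Belmans–Smirnov conjecture on the higher cohomology of polyvector fields on generalised Grassmannians. It is false for OGr(n−1,2n+1), n ≥ 4, and true in every other case.

## 1. Introduction

A smooth projective variety X satisfies *Bott vanishing* if $H^q(X,\Omega^p_X\otimes\mathcal L)=0$ for all q > 0, all p and all ample line bundles $\mathcal L$. In characteristic zero, X is *Hochschild global* if $H^q(X,\Lambda^pT_X)=0$ for all q > 0 and all p. For a Fano variety, this is the case $\mathcal L=\omega_X^{-1}$ of Bott vanishing.

### Previous results

**Bott vanishing.** Products of projective spaces satisfy Bott vanishing [Bo]. The Buch–Thomsen–Lauritzen–Mehta conjecture ([BTLM, Remark 2], as formulated in [Be]) says that no other flag variety does. It was known for:

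- Hermitian symmetric spaces and point–hyperplane incidence varieties, by [BTLM] using work of Snow;
- adjoint and coadjoint varieties, by Belmans [Be];
- most isotropic Grassmannians, by Fonarev [F];
- finitely many further examples found by computer [BS, NS].

The related statement about lifting Frobenius was proved by another method in [AWZ].

**Hochschild globality.** Let G be simple and P maximal. Belmans and Smirnov proved that G/P is Hochschild global if it is (co)minuscule or (co)adjoint [BS, Theorem A], and they conjectured the converse [BS, Conjecture F]. They checked it by computer up to rank 10, except for type E₈ and the family OGr(n−1,2n+1), n ≥ 4, which they flagged as a possible exception. Fonarev [F] proved the conjecture in classical types outside this family, and noted that even OGr(3,9) was open.

For full flag varieties, computer calculations show globality in rank ≤ 3 and in type A₄ ([HV], see [BS, §1]). They show failure in some examples, such as A₅, D₅ and F₄ [BS, NS].

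### New results

**Theorem A.** *Let G be a semisimple group over an algebraically closed field of any characteristic, and let P be a reduced parabolic subgroup. Then G/P satisfies Bott vanishing if and only if it is a product of projective spaces.*

**Theorem B.** *Let G be a complex simple group and P a maximal parabolic subgroup. Then G/P is Hochschild global if and only if it is (co)minuscule, (co)adjoint, or OGr(n−1,2n+1) with n ≥ 4.*

The new cases of Theorem B are the infinite family of counterexamples to the conjecture and the seven non-adjoint varieties of type E₈. The argument also recovers all the known cases of the conjecture without a computer.

**Theorem C.** *Let G be complex simple of rank ≥ 4 and not of type A₄. Then G/B is not Hochschild global.*

Together with the computations of [HV], this completes the classification for full flag varieties.

### Method

We use two ideas from Ginzburg's paper [G].

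The first is to single out the constant sheaf inside the intersection complex of a spherical Schubert variety, and to read off its meaning on the Langlands dual side. We apply this to stalks rather than to global cohomology. It produces Dolbeault classes on G/P from the Möbius function of the dominance order, and these prove Theorem A.

The second, used in [G, §4] and attributed there to Jantzen and Miličić, is the Koszul complex of a homogeneous subbundle of $\mathfrak g\otimes\mathcal O$ (see also [Br]). Ginzburg resolves symmetric powers by exterior powers. We resolve $\Lambda^pT$ by symmetric powers of the isotropy bundle, where cancellation is much easier to control. This proves Theorems B and C.

## 2. Conventions

Except at the end of §4, G is a simply connected complex simple group. We use the numbering and root tables of [Bou].

The Borel subgroup B corresponds to the *negative* roots. For P ⊃ B write $\mathfrak p=\mathfrak l\oplus\mathfrak n$, with $\mathfrak l$ the Levi factor. A simple root is *marked* if it is not a root of $\mathfrak l$. Let $R_P$ be the set of positive roots that are not roots of $\mathfrak l$. The weights of $\mathfrak n$ are $-R_P$.

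For a B-module M, let $H^q(M)$ be the cohomology of the associated bundle on G/B. If M is a P-module, this is also the cohomology of the associated bundle on X = G/P. The bundles $T_X$ and $\Omega_X$ correspond to $\mathfrak g/\mathfrak p$ and $\mathfrak n$.

Write $V_\mu$ for the irreducible module of highest weight μ, and $\chi_\mu$ for its character. Write η ≤ ξ if ξ−η is a sum of positive roots, and ht for height. Put $w\cdot\xi=w(\xi+\rho)-\rho$. If ξ+ρ is regular, its *index* is
$$\operatorname{ind}\xi=\#\{\gamma>0:(\xi+\rho,\gamma)<0\}.$$

Bott's theorem [Bo] says that $H^*(\xi)=0$ if ξ+ρ is singular. Otherwise $H^*(\xi)$ is $V_\mu$ placed in degree ind ξ, where μ is the dominant weight in W·ξ. The same holds for the irreducible P-module of highest weight ξ. Filtering a finite-dimensional B-module M by characters gives:

> **(2.1)** If $V_\mu$ occurs in $H^q(M)$, then M has a weight in W·μ of index q.

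## 3. Dolbeault cohomology and the Möbius function

For a dominant weight λ, mark the simple roots not orthogonal to λ. This gives a parabolic P and an ample line bundle $\mathcal L_\lambda$ on $X_\lambda=G/P$. Let Möb be the Möbius function of the poset of dominant weights.

**Theorem 3.1.** *Let μ ≤ λ be dominant and let d = ht(λ−μ). Then*
$$\sum_q(-1)^q\,[H^q(X_\lambda,\Omega^d\otimes\mathcal L_\lambda):V_\mu]=(-1)^d\,\text{Möb}(\mu,\lambda).$$

*Proof.* Put
$$P_\lambda(t)=\sum_{p,q}(-t)^p(-1)^q\operatorname{ch}H^q(X_\lambda,\Omega^p\otimes\mathcal L_\lambda).$$
By Bott's theorem and Weyl's character formula,
$$P_\lambda(t)=\sum_{w\in W}w\left(e^\lambda\,\frac{\prod_{\gamma\in R_P}(1-te^{-\gamma})}{\prod_{\gamma>0}(1-e^{-\gamma})}\right).$$
This is the Hall–Littlewood polynomial of λ.

Let $IC_\lambda$ be the intersection complex of the spherical Schubert variety $\overline{\mathrm{Gr}}_\lambda$ of the Langlands dual group. As in [G], normalise it to lie in degree 0 on the open orbit. The theorem of Lusztig and Kato [Lu, Ka] states that
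$$\chi_\lambda=\sum_{\mu\le\lambda}t^{\operatorname{ht}(\lambda-\mu)}\,h_{\lambda\mu}(t^{-1})\,P_\mu(t),\qquad h_{\lambda\mu}(u)=\sum_{i\ge0}u^i\dim\mathcal H^{2i}_\mu(IC_\lambda).\tag{3.1}$$
Here μ runs over dominant weights, and $\mathcal H_\mu$ denotes a stalk on $\mathrm{Gr}_\mu$.

Schubert varieties are normal. Hence the canonical map $\mathbb C\to IC_\lambda$ of [G, §2] identifies the constant sheaf with $\mathcal H^0(IC_\lambda)$. Thus $h_{\lambda\mu}(0)=1$ for all μ ≤ λ; this is the familiar constant term of Kazhdan–Lusztig polynomials.

So the unitriangular matrix h(u) specialises at u = 0 to the incidence matrix of the dominance order. Its inverse g(u) has polynomial entries, and $g_{\lambda\mu}(0)=\text{Möb}(\mu,\lambda)$. Inverting (3.1) gives
$$P_\lambda(t)=\sum_{\mu\le\lambda}t^{\operatorname{ht}(\lambda-\mu)}\,g_{\lambda\mu}(t^{-1})\,\chi_\mu .$$
Now take the coefficient of $t^d\chi_\mu$. ∎

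## 4. Proof of Theorem A

Let P ≠ G, and let λ be the sum of the fundamental weights of the marked nodes, so that $X_\lambda=X$.

**Proposition 4.1.** *If λ is not minuscule, then $H^q(X,\Omega^d\otimes\mathcal L_\lambda)\neq0$ for some d and some q > 0.*

*Proof.* The nonzero minimal dominant weights are exactly the minuscule ones. So λ covers some dominant weight μ. Put d = ht(λ−μ). Since Möb(μ,λ) = −1, the sum in Theorem 3.1 equals $(-1)^{d-1}$.

Suppose that $\Omega^d\otimes\mathcal L_\lambda$ has no higher cohomology. Then d is odd and $V_\mu$ occurs in $H^0$. By (2.1), μ is a weight of $\Lambda^d\mathfrak n\otimes\lambda$. So λ−μ is a sum of d distinct roots from $R_P$. Their heights add up to d, so they are distinct marked simple roots.

Let α be one of them. We have $\langle\lambda-\alpha,\alpha^\vee\rangle=-1$ and $\langle\mu,\alpha^\vee\rangle\ge0$. Hence another one of them, α′, is adjacent to α. Then ν = λ−α−α′ is dominant and μ ≤ ν < λ. Since λ covers μ, we get μ = ν and d = 2. This contradicts the fact that d is odd. ∎

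The minuscule case is contained in [BTLM, §4]. We include a short uniform proof.

**Proposition 4.2.** *Suppose $\lambda=\omega_i$ is minuscule, and i is neither an end node of type Aₙ nor node 1 of type Cₙ (where B₂ = C₂). Then Bott vanishing fails for X.*

*Proof.* Since $B_n/P_n\cong D_{n+1}/P_{n+1}$, we may assume G is simply laced. Then $\mathfrak n$ is abelian, so $\Lambda^p\mathfrak n$ is a direct sum of irreducible P-modules.

There is a subdiagram J of type $D_m$, m ≥ 3, in which i is node 1. If i has two neighbours, take i and two neighbours, which gives D₃ = A₃. Otherwise take the path from i to the branch node, together with the other two neighbours of the branch node.

Use standard coordinates on the span of J, so that $\alpha_i=\varepsilon_1-\varepsilon_2$. Let
$$\Phi=\{\varepsilon_1\pm\varepsilon_a:2\le a\le m\}\setminus\{\varepsilon_1+\varepsilon_2\}.$$
If γ ∈ Φ, α is an unmarked simple root and γ−α is a root, then γ−α ∈ Φ. So the wedge of the root vectors for −Φ is an $\mathfrak l$-highest weight vector. Therefore $\Omega^{2m-3}\otimes\mathcal L_{(2m-4)\omega_i}$ has an irreducible summand of highest weight
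$$(2m-4)\omega_i-\sum_{\gamma\in\Phi}\gamma=\mu-\alpha_i,\qquad\text{where }\mu=(2m-4)(\omega_i-\varepsilon_1).$$

The weight μ is orthogonal to J. It is dominant, because ε₁ is a nonnegative combination of the simple roots in J. Hence $\mu-\alpha_i=s_i\cdot\mu$, and the summand has $H^1=V_\mu\ne0$. ∎

*Proof of Theorem A.* The variety G/P and its ample line bundles $\mathcal L_\lambda$ are obtained by base change from ℤ. By semicontinuity, the non-vanishing in Propositions 4.1 and 4.2 holds in every characteristic. The marked diagrams excluded in Proposition 4.2 give projective spaces in every characteristic.

For semisimple G, the variety G/P is a product of flag varieties of simple groups. By the Künneth formula, failure on one factor implies failure on the product. This proves necessity. Sufficiency is Bott vanishing for projective spaces, combined with Künneth. ∎

## 5. A Koszul criterion for Hochschild globality

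**Proposition 5.1.** *X = G/P is Hochschild global if and only if $H^d(S^j\mathfrak p)=0$ for all d > j ≥ 0.*

*Proof.* The sequence $0\to\mathfrak p\to\mathfrak g\to\mathfrak g/\mathfrak p\to0$ gives an exact Koszul complex
$$0\to S^j\mathfrak p\to S^{j-1}\mathfrak p\otimes\mathfrak g\to\cdots\to\Lambda^j\mathfrak g\to\Lambda^j(\mathfrak g/\mathfrak p)\to0 .$$
So $\Lambda^jT_X$ has a resolution K with $S^a\mathfrak p\otimes\Lambda^{j-a}\mathfrak g$ in degree −a. The bundles attached to $\Lambda^{j-a}\mathfrak g$ are trivial. If the stated vanishing holds, K has no hypercohomology in positive degrees, so X is Hochschild global.

Otherwise choose j minimal such that $H^d(S^j\mathfrak p)\ne0$ for some d > j. The subcomplex of K formed by the terms with a < j has no hypercohomology in positive degrees. The long exact sequence then gives
$$H^{d-j}(X,\Lambda^jT_X)\cong H^d(S^j\mathfrak p)\neq0.\qquad∎$$

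## 6. OGr(n−1,2n+1) is Hochschild global

For $\xi\in\mathbb Z^n$ put $\|\xi\|_1=\sum_a|\xi_a|$. The next lemma is a signed version of an inequality of Diaconis and Graham [DG].

**Lemma 6.1.** *In type Bₙ, if $\xi\in\mathbb Z^n$ and ξ+ρ is regular, then $\operatorname{ind}\xi\le\|\xi\|_1$.*

*Proof.* Put y = ρ and x = ξ+ρ. Extend both to the indices ±1,…,±n by $x_{-a}=-x_a$ and $y_{-a}=-y_a$. Each list then consists of 2n distinct elements of ℤ+½.

Call (a,b) an *inversion* if $y_a<y_b$ and $x_a>x_b$. Let r be the number of a > 0 with $x_a<0$. A long positive root that is negative on x gives two inversions, and a short one gives one. So there are exactly 2 ind ξ − r inversions.

Each inversion is of one of two kinds.

1. $y_a\le x_b<x_a$. Then $x_a>y_a$, and for fixed a there are at most $x_a-y_a$ choices of b.
2. $x_b<y_a<y_b$. Then $x_b<y_b$, and for fixed b there are at most $y_b-x_b-1$ choices of a.

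Let s be the number of nonzero coordinates of ξ. There are at most $\|\xi\|_1$ inversions of the first kind, and at most $\|\xi\|_1-s$ of the second. Thus
$$2\operatorname{ind}\xi-r\le2\|\xi\|_1-s.$$
Since r ≤ s, the lemma follows. ∎

**Theorem 6.2.** *OGr(n−1,2n+1) is Hochschild global for every n ≥ 2.*

*Proof.* Let $V=\mathbb C^{2n+1}$, and let U be the isotropic subspace of dimension n−1 stabilised by P. Under $\mathfrak g=\Lambda^2V$ we have $\mathfrak p=U\wedge V+\Lambda^2U^\perp$. Put $A=U\wedge V$ and $C=\Lambda^2(U^\perp/U)$. There are exact sequences of P-modules
$$0\to A\to\mathfrak p\to C\to0,\qquad 0\to S^2U\to U\otimes V\to A\to0 .$$
The weights of U are $-\varepsilon_1,\dots,-\varepsilon_{n-1}$. Since $\dim U^\perp/U=3$, the weights of C are 0 and $\pm\varepsilon_n$.

By the first sequence, $S^j\mathfrak p$ is filtered by the modules $S^aA\otimes S^mC$ with a+m = j. By the second, each of these has a Koszul resolution whose term in degree −c is
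$$K_c=\Lambda^c(S^2U)\otimes S^{a-c}(U\otimes V)\otimes S^mC,\qquad 0\le c\le a.$$

The bundle attached to V is trivial. So, forgetting equivariance, the bundle attached to $K_c$ is isomorphic to the one attached to
$$\Lambda^c(S^2U)\otimes S^{a-c}(U^{\oplus(2n+1)})\otimes S^mC .$$
Every weight ξ of this last module lies in $\mathbb Z^n$ and satisfies
$$\|\xi\|_1\le 2c+(a-c)+m=j+c.$$
By (2.1) and Lemma 6.1, $H^d(K_c)=0$ for d > j+c. Hence $H^d(S^aA\otimes S^mC)=0$ for d > j, and so $H^d(S^j\mathfrak p)=0$ for d > j. Apply Proposition 5.1. ∎

## 7. A criterion for non-vanishing

**Lemma 7.1.** *Let ξ be a weight of a finite-dimensional B-module M, with ξ+ρ regular. Suppose that no weight of M in W·ξ is strictly larger or strictly smaller than ξ. Then $H^{\operatorname{ind}\xi}(M)\ne0$.*

*Proof.* Let μ be the dominant weight in W·ξ. Let M′ be the submodule spanned by the weight spaces $M_\eta$ with η ≤ ξ. Let M″ be the quotient of M by the span of the $M_\eta$ with η ≱ ξ. The composite M′ → M → M″ factors as
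$$M'\twoheadrightarrow M_\xi\hookrightarrow M''.$$
The kernel of the first map has weights < ξ, and the cokernel of the second has weights > ξ. By the hypothesis and (2.1), both maps induce isomorphisms on the $V_\mu$-isotypic part of cohomology. This part is nonzero for $M_\xi$ in degree ind ξ, and the composite factors through $H^{\operatorname{ind}\xi}(M)$. ∎

Call a long positive root β *obstructing* if there is an integer j ≥ 1 such that jβ+ρ is regular and ind(jβ) > j. In simply laced types all roots count as long.

**Theorem 7.2.** *Let β be obstructing. Then G/P is not Hochschild global in either of these cases:*

*(a) β is the highest root of a simple factor of $\mathfrak l$;*

*(b) β is simple and P = B.*

*Proof.* We compare norms, as in Kostant [Ko]. The number |η+ρ| is constant on dot orbits. Let ξ = ±mβ, and let η < ξ be a weight of $S^m\mathfrak p$. Then |η| ≤ |ξ|, because β is long. Also (η,ρ) < (ξ,ρ). So |η+ρ| < |ξ+ρ|, and η ∉ W·ξ. To apply Lemma 7.1 to such a ξ, it therefore suffices to examine weights larger than ξ.

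Choose j as in the definition of an obstructing root.

(a) Take $M=S^j\mathfrak p$ and ξ = jβ. Let η ≥ ξ be a sum of j weights of $\mathfrak p$. Every weight of $\mathfrak p$ has nonpositive coefficients at the marked nodes, so all j summands are weights of $\mathfrak l$.

For a weight of $\mathfrak l$, the sum of its coefficients over the support of β is at most ht β, with equality only for β itself. So η = ξ. By Lemma 7.1, $H^d(S^j\mathfrak p)\ne0$ for d = ind(jβ) > j.

(b) Take $M=S^{j+1}\mathfrak b$ and $\xi=-(j+1)\beta=s_\beta\cdot(j\beta)$. Then ind ξ = ind(jβ)+1 > j+1. A weight η > ξ of M has the form −aβ with 0 ≤ a ≤ j, and
$$|\eta+\rho|^2-|\rho|^2=a(a-1)|\beta|^2<(j+1)j\,|\beta|^2=|\xi+\rho|^2-|\rho|^2 .$$
By Lemma 7.1, $H^{\operatorname{ind}\xi}(S^{j+1}\mathfrak b)\neq0$.

In both cases Proposition 5.1 finishes the proof. ∎

To test whether β is obstructing, attach to each positive root γ with (γ,β) < 0 its *threshold*
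$$(\rho,\gamma)/|(\beta,\gamma)|.$$
In simply laced types this is ht γ. For j ≥ 1, the weight jβ+ρ is regular exactly when j is not a threshold. In that case ind(jβ) is the number of thresholds below j, counted with multiplicity.

**Lemma 7.3.** *In type E, let $\theta=\omega_a$ be the highest root. Every positive root β orthogonal to both θ and $\alpha_a$ is obstructing.*

*Proof.* Let h be the Coxeter number and normalise so that (β,β) = 2. Let $N_\pm$ be the number of positive roots γ with (γ,β) = ±1. Then
$$2\operatorname{ht}\beta=(2\rho,\beta)=2+N_+-N_- .$$
The sum $N_++N_-$ is the same for all roots, because they are conjugate. For θ we have $N_-=0$ and height h−1, so the sum is 2h−4. Hence $N_-=h-1-\operatorname{ht}\beta$.

If γ > 0 and (γ,β) = −1, then γ+β is a root not orthogonal to β. The only roots of height ≥ h−2 are θ and $\theta-\alpha_a$, and both are orthogonal to β. So ht γ ≤ h−3−ht β. For the same reason ht β ≤ h−3.

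Thus j = h−2−ht β is positive and exceeds every threshold, and $\operatorname{ind}(j\beta)=N_-=j+1$. ∎

## 8. Proofs of Theorems B and C

### Proof of Theorem B

The listed varieties are Hochschild global by [BS, Theorem A] and Theorem 6.2. The remaining marked nodes k are:

| Type | Marked node k |
|---|---|
| Bₙ, Dₙ | 3 ≤ k ≤ n−2 |
| Cₙ | 3 ≤ k ≤ n−1 |
| F₄ | 2, 3 |
| E₆ | 3, 4, 5 |
| E₇ | 2, …, 6 |
| E₈ | 1, …, 7 |

In each case we exhibit an obstructing root β that is the highest root of a simple factor of $\mathfrak l$. Theorem 7.2(a) then applies.

**Types Bₙ and Dₙ.** Take $\beta=\varepsilon_{k+1}+\varepsilon_{k+2}$. The positive roots pairing negatively with β are $\varepsilon_a-\varepsilon_{k+1}$ and $\varepsilon_a-\varepsilon_{k+2}$ for a ≤ k. Their thresholds are 1,…,k and 2,…,k+1. For j = k+2 the index is 2k > j.

**Type Cₙ.** Take $\beta=2\varepsilon_{k+1}$. The relevant roots are $\varepsilon_a-\varepsilon_{k+1}$ for a ≤ k, with thresholds 1/2, 2/2, …, k/2. For j = k−1 the index is k > j.

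**Type F₄.** Here ρ = ½(11,5,3,1).

For k = 2 take $\beta=\alpha_1=\varepsilon_2-\varepsilon_3$. The relevant roots are
$$\varepsilon_3-\varepsilon_4,\quad\varepsilon_3,\quad\varepsilon_3+\varepsilon_4,\quad\tfrac12(1,-1,1,\mp1),\quad\varepsilon_1-\varepsilon_2,\quad\varepsilon_1+\varepsilon_3 .$$
Their thresholds are 1, 3/2, 2, 2, 5/2, 3, 7. For j = 4 the index is 6.

For k = 3 take $\beta=\alpha_1+\alpha_2=\varepsilon_2-\varepsilon_4$. The relevant roots are
$$\varepsilon_4,\quad\varepsilon_3+\varepsilon_4,\quad\tfrac12(1,-1,\mp1,1),\quad\varepsilon_1-\varepsilon_2,\quad\varepsilon_1+\varepsilon_4 .$$
Their thresholds are 1/2, 2, 1, 5/2, 3, 6. For j = 4 the index is 5.

**Type E, with k not an end node.** The node a of Lemma 7.3 is an end node. Deleting k leaves a component that does not contain a. Its highest root is orthogonal to $\alpha_a$ and to $\theta=\omega_a$, so it is obstructing.

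Three cases remain. Write $c_i$ for the coefficient of $\alpha_i$ in a positive root γ.

**Type Eₙ, with n = 7, 8 and k = 2.** Take $\beta=\alpha_1+\alpha_3+\dots+\alpha_n$. Then $(\gamma,\beta)=c_1+c_n-c_2$.

The relevant roots with c₂ = 1 are the roots containing α₂ in the subdiagram $D_{n-2}$ on the nodes 2,…,n−1. For n = 7 there are 10 of them, of height at most 7. For n = 8 there are 15, of height at most 9. Every root with c₂ ≥ 2 has height at least 11; the lowest is the highest root of E₆.

So j = 8 gives index 10 in E₇, and j = 10 gives index 15 in E₈.

**Type E₈, with k = 1.** Take β to be the highest root of the subdiagram D₇. Then $(\gamma,\beta)=c_7-c_1$.

The relevant roots with c₁ = 1 are the 16 roots of E₆ containing α₁, and they have height at most 11. Every root with c₁ = 2 has height at least 17; the lowest is the highest root of E₇. So j = 12 gives index 16. ∎

### Proof of Theorem C

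By Theorem 7.2(b), it suffices to find an obstructing simple root.

The computations above provide $\alpha_n$ in type Cₙ for n ≥ 4 and in type Dₙ for n ≥ 5, and α₁ in F₄. Lemma 7.3 provides α₁ in E₆ and E₈, and α₇ in E₇. The other cases are in the following table.

| Type | β | Thresholds | j | ind(jβ) |
|---|---|---|---|---|
| Aₙ, n ≥ 5 | α₃ | 1, 2; 1,…,n−3 | n−2 | n−1 |
| Bₙ, n ≥ 4 | α₂ | 1; n−5/2; 1,…,2n−6; 2n−3 | 2n−5 | 2n−4 |
| D₄ | α₂ | 1, 1, 1, 4 | 2 | 3 |

In each row j is not a threshold and ind(jβ) > j. ∎
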